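\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dist}{\operatorname{dist}}

\title{A necessary and sufficient condition for the orbital stability of bound states of nonlinear Schr\"odinger equations with linear and nonlinear optical lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which positive bound states of nonlinear Schr\"odinger (NLS) equations with linear and nonlinear optical lattices (OLs) are orbitally stable. When the exponent is an odd integer, as the critical exponent is in dimensions one and two, a bound state is stable if and only if it is a strict local minimizer of the energy at fixed mass, up to phase. The lattices are arbitrary bounded functions, the semiclassical parameter need not be small, and no non-degeneracy is assumed. For single-spike states we remove the sign and parity conditions of Lin, Wei and Yao, and in dimensions one and two we decide the borderline case. The same proof gives the converse of the Lagrange--Dirichlet theorem for analytic mechanical systems, including non-strict minima.
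\end{abstract}

\section{Introduction}

A Bose--Einstein condensate can be given a spatial structure by two kinds of optical lattice. A linear OL acts as an external potential, while a nonlinear OL modulates the scattering length. In the mean-field model both appear as coefficients of an NLS equation, which after scaling reads
\begin{equation}\label{nls}
-ih\frac{\partial\psi}{\partial t}=h^2\Delta\psi-V\psi+m|\psi|^{p-1}\psi,\qquad x\in\R^N,\ t>0 .
\end{equation}
The condensate corresponds to $p=3$, which is the critical exponent $p=1+4/N$ when $N=2$. We assume throughout that $h>0$, that $V,m\in L^\infty(\R^N)$ are real, and that $p>1$ and $(N-2)p<N+2$. Then (\ref{nls}) is locally well posed in $H^1$, a solution continues as long as it is bounded in $H^1$, and it conserves $\|\psi\|_2$ and
\[
E(\psi)=\int_{\R^N}\Big[\frac{h^2}{2}|\nabla\psi|^2+\frac V2|\psi|^2-\frac{m}{p+1}|\psi|^{p+1}\Big]dx
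\]
(cf.~\cite{C}). Bright solitons are modelled by bound states $e^{i\lambda t/h}u(x)$, where
\begin{equation}\label{ell}
h^2\Delta u-(V+\lambda)u+mu^p=0,\qquad 0<u\in H^1(\R^N).
\end{equation}
We always suppose that $-\lambda<\inf\sigma_{\rm ess}(-h^2\Delta+V)$, which is true if $\inf V+\lambda>0$. Write $\dist(\phi)=\inf_\theta\|\phi-e^{i\theta}u\|_{H^1}$. The bound state is \emph{orbitally stable} if for every $\epsilon>0$, all solutions with $\dist(\psi(0))$ small enough are global and satisfy $\sup_{t\ge0}\dist(\psi(t))<\epsilon$. Otherwise it is \emph{orbitally unstable}.

Set
\[
L_+=-h^2\Delta+V+\lambda-pmu^{p-1},\qquad L_-=-h^2\Delta+V+\lambda-mu^{p-1}.
\]
If $L_+$ is invertible, then $u$ lies on a branch $u_\mu$ of solutions with frequencies $\mu$ near $\lambda$, and we put $d(\mu)=E(u_\mu)+\frac\mu2\|u_\mu\|_2^2$. When $d''(\lambda)\neq0$, the theory of \cite{GSS1,GSS2} gives a sufficient condition for stability and a parity condition for instability. For the critical exponent, linear OLs were studied in \cite{LW}, and one-dimensional nonlinear OLs in \cite{FSW}. Lin, Wei and Yao \cite{LWY} treated both lattices, for $N\le3$, small $h$, and a single spike at a non-degenerate critical point $x_0$ of $G=(V+\lambda)m^{-N/2}$. Their main theorem concerns $V\equiv0$. It assumes that
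\begin{align*}
\Theta={}&C_{N,1}|\Delta m|^2+C_{N,2}\big(N\|\nabla^2m\|_2^2-|\Delta m|^2\big)\\
&+C_{N,3}\,m\,\nabla\Delta m\cdot(\nabla^2m)^{-1}\nabla\Delta m-m\Delta^2m
\end{align*}
is positive at $x_0$, where the $C_{N,i}$ are the explicit constants of \cite[Theorem 1.1]{LWY}. It concludes stability if $x_0$ is a local maximum of $m$, and instability if $\nabla^2m(x_0)$ has an odd number of positive eigenvalues.

For nonlinearities independent of $x$, Ackermann and Weth \cite{AW} removed the parity condition: a positive bound state is unstable as soon as the Hessian of $E$ at fixed mass has a negative direction (see also \cite{Gri,GO}). If this Hessian is nonnegative but degenerate, linearization does not decide the question. The results of Comech and Pelinovsky \cite{CP}, Ohta \cite{O} and Maeda \cite{M} apply when it degenerates in a single direction besides the phase.

Our main result allows any degeneracy. We call $u$ a \emph{strict local minimizer} if $E(\phi)>E(u)$ whenever $\|\phi\|_2=\|u\|_2$ and $\dist(\phi)$ is positive and small enough.

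\begin{thm}\label{T1}
Let $u$ solve (\ref{ell}).
\begin{enumerate}
\item[(i)] If $p$ is an odd integer, then $e^{i\lambda t/h}u$ is orbitally stable if and only if $u$ is a strict local minimizer.
\item[(ii)] For every $p$, the bound state is orbitally stable if $u$ is a strict local minimizer. It is orbitally unstable if $\langle L_+f,f\rangle<0$ for some real $f\in H^1$ orthogonal to $u$ in $L^2$, and in particular if $L_+$ has at least two negative eigenvalues.
\end{enumerate}
\end{thm}

\noindent{\bf Remark 1:} Part (i) covers the critical exponent for $N=1,2$ and the cubic equation for $N\le3$. It applies to any number of spikes and to degenerate critical points of $G$. The new assertion is the necessity in (i). Part (ii) is essentially known (cf.~\cite{GSS1,AW}), and we include a short proof that allows a variable $m$. Part (i) uses the analyticity of $E$. We do not prove it for other exponents, such as the critical exponent when $N\ge3$.

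\medskip
In the setting of \cite{LWY} we obtain the following classification.

\begin{thm}\label{T2}
Let $N\le3$, $p=1+4/N$, $\lambda>0$ and $\inf m>0$. Assume either that $V\equiv0$ and $m\in C^4$, or that $\inf V>0$ and $V,m\in C^2$, with these derivatives growing at most exponentially. Let $u_h$ be the single-spike solution concentrating at a non-degenerate critical point $x_0$ of $G$. For small $h$, the bound state $\psi_h=e^{i\lambda t/h}u_h$ has the following properties.
\begin{enumerate}
\item[(a)] If $x_0$ is not a local minimum of $G$, then $\psi_h$ is orbitally unstable.
\item[(b)] Let $x_0$ be a local minimum of $G$. Then $\psi_h$ is orbitally stable if $d''(\lambda)>0$ and unstable if $d''(\lambda)<0$. For $N\le2$, it is stable if and only if $d$ is strictly convex near $\lambda$.
\item[(c)] If $V\equiv0$ and $\Theta(x_0)\ne0$, then $\psi_h$ is orbitally stable if and only if $x_0$ is a local maximum of $m$ and $\Theta(x_0)>0$.
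\end{enumerate}
\end{thm}

\noindent{\bf Remark 2:} Parts (a) and (c) use only Theorem~\ref{T1}(ii). The last assertion of (b) covers every borderline case for $N\le2$, including $\Theta(x_0)=0$ and the case where $d$ is affine.

\medskip
The necessity in Theorem~\ref{T1}(i) is an infinite-dimensional converse of the Lagrange--Dirichlet theorem. Our proof also gives the classical statement.

\begin{thm}\label{T3}
For a mechanical system with finitely many degrees of freedom and real analytic kinetic and potential energies, an equilibrium is Lyapunov stable if and only if it is a strict local minimum of the potential.
\end{thm}

\noindent{\bf Remark 3:} This question goes back to Lyapunov. Instability at a critical point which is not a local minimum was announced by Palamodov \cite{Pal}; see also the preprint \cite{B}. Yuan \cite{Y} recently obtained it for Newton's equation by constructing asymptotic motions of zero energy. To our knowledge, non-strict minima had been treated only in special cases \cite{LP,BMP,BP}. We use none of these results.

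\medskip
We find an escaping motion as a formal series, by successive minimizations, and then show by an energy estimate that true solutions follow it. Formal series were used for this purpose by Kozlov and Palamodov \cite{KP}, and our iteration is in the spirit of the Newton polygon method of \cite{GS}. The estimate needs a vector field along which the logarithmic derivative of the potential is bounded. Such fields were used for instability in \cite{BP}. We obtain ours from the Lipschitz stratifications of Mostowski and Parusi\'nski.

Section 2 reduces the equation and states two key lemmas. Theorem~\ref{T1} is proved in Section 3, and Theorems~\ref{T2} and \ref{T3} in Section 4. The key lemmas are proved in Appendices A and B.

\section{Preliminaries}

Rescaling $x$ and $t$, we take $h=1$. Let $\langle\cdot,\cdot\rangle$ be the real $L^2$ product and $X=\{f\in H^1(\R^N;\R):\langle f,u\rangle=0\}$. If $\|\psi\|_2=\|u\|_2$ and $\dist(\psi)$ is small, then $\psi$ has a unique representation
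\[
\psi=e^{i\theta}(\rho u+f+ig),\qquad z=(f,g)\in X\times X,\qquad \rho=\big(1-\|z\|_2^2/\|u\|_2^2\big)^{1/2},
\]
and $\|z\|_{H^1}$ is comparable to $\dist(\psi)$. Put
\[
H(z)=E(\rho u+f+ig)-E(u),\qquad \omega(z,\tilde z)=\langle f,\tilde g\rangle-\langle g,\tilde f\rangle .
\]

\begin{lem}\label{L1}
Along a solution of (\ref{nls}), $H(z)$ is constant and
\begin{equation}\label{ham}
\frac{d}{dt}\,\omega(z,\zeta)=dH(z)\zeta\qquad\text{for all }\zeta\in X\times X.
\end{equation}
The function $H$ is $C^2$, even in $g$, and analytic if $p$ is odd. Moreover $H(0)=0$, $dH(0)=0$ and $d^2H(0)[z,z]=\langle A_+f,f\rangle+\langle A_-g,g\rangle$, where $A_-:X\to X^*$ is coercive and $A_+$ is the sum of a coercive and a compact operator.
\end{lem}

\begin{proof}
The function $\phi=\rho u+f+ig$ satisfies $i\dot\phi-\dot\theta\phi=E'(\phi)$. Pairing with $u$ gives $\dot\theta=-\langle E'(\phi),u\rangle/(\rho\|u\|_2^2)$. Pairing with $\zeta$, and using $d\rho\,\zeta=-\langle z,\zeta\rangle/(\rho\|u\|_2^2)$, gives (\ref{ham}). Since $E'(u)=-\lambda u$, the forms $A_\pm$ are the restrictions of $L_\pm$ to $X$. The essential spectra of $L_\pm$ are positive. As $L_-u=0$ and $u>0$, zero is the simple lowest eigenvalue of $L_-$. Finally, $E$ is a continuous polynomial when $p$ is odd.
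\end{proof}

The analysis of (\ref{ham}) below uses only Lemma~\ref{L1} and local solvability.

Minimize $\langle A_+f,f\rangle/\langle A_-^{-1}f,f\rangle$ successively, as in an eigenvalue problem. As long as $A_+$ is not coercive on the current subspace, the infimum is nonpositive and attained, and this happens only finitely often. We obtain $n\ge0$, numbers $\mu_1\le\dots\le\mu_n\le0$, and vectors $e_j$ and $e_j^*=A_-^{-1}e_j$ in $X$ with $A_+e_j=\mu_je_j^*$ and $\langle e_i,e_j^*\rangle=\delta_{ij}$. Decompose
\[
f=\sum q_je_j+f^\sharp,\quad g=\sum\pi_je_j^*+g^\sharp,\qquad \langle f^\sharp,e_j^*\rangle=\langle g^\sharp,e_j\rangle=0 .
\]
Then
\begin{equation}\label{hess}
d^2H(0)[z,z]=\sum\mu_jq_j^2+|\pi|^2+\langle A_+f^\sharp,f^\sharp\rangle+\langle A_-g^\sharp,g^\sharp\rangle,
\end{equation}
and the last two forms are coercive. With $w=(f^\sharp,\pi,g^\sharp)$ we have
\begin{equation}\label{om}
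\omega(z,\tilde z)=q\cdot\tilde\pi-\pi\cdot\tilde q+\omega^\sharp(w,\tilde w),\qquad
\omega^\sharp(w,\tilde w)=\langle f^\sharp,\tilde g^\sharp\rangle-\langle g^\sharp,\tilde f^\sharp\rangle .
\end{equation}

\begin{lem}\label{L2}
If $\mu_1<0$, then $z=0$ is unstable.
\end{lem}

\begin{proof}
Where $H\le0$, (\ref{hess}) gives $\|z\|\le C|q|$. Hence $\dot q=\pi+o(|q|)$ and $\dot\pi_j=-\mu_jq_j+o(|q|)$. For small fixed $\delta>0$ put
\[
J=\sum_{\mu_j<0}q_j\pi_j-\sum_{\mu_j=0}(\pi_j^2+\delta^2q_j^2),\qquad r^2=\sum_{\mu_j<0}(q_j^2+\pi_j^2).
\]
Where also $J>0$, the second sum in $J$ is at most $r^2/2$. So near $z=0$,
\[
\dot J\ge\sum_{\mu_j<0}(\pi_j^2+|\mu_j|q_j^2)-\delta r^2-o(r^2)\ge cJ .
\]
The data with $q_1>0$ small, $\pi_1=|\mu_1|^{1/2}q_1/2$ and all other components zero have $H<0<J$. These solutions leave a fixed neighborhood of $0$.
\end{proof}

Suppose now that all $\mu_j$ vanish. Let $f^\sharp=\varphi(q)$ be the small solution of $\partial_{f^\sharp}H=0$ at $g=0$, and let $U(q)$ be the value of $H$ there. Since $H$ is even in $g$, Taylor's formula gives
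\begin{equation}\label{coer}
H(z)\ge U(q)+c\big(\|f^\sharp-\varphi(q)\|^2+\|g\|^2\big).
\end{equation}
Thus $H$ has a strict local minimum at $0$ if and only if $U$ has one.

\begin{lem}\label{L3}
If $H$ has a strict local minimum at $0$, then $z=0$ is stable and the bound state is orbitally stable.
\end{lem}

\begin{proof}
No $\mu_j$ is negative. By (\ref{coer}) and compactness in $q$, the infimum of $H$ on each small sphere about $0$ is positive. This proves the first claim. For a solution $\psi$ of arbitrary mass, consider the continuous curve $\|u\|_2\psi/\|\psi\|_2$. While it stays near the orbit, its energy differs from $E(\psi(0))$ by $O(|\|\psi\|_2-\|u\|_2|)$. So it cannot reach a given sphere if $\dist(\psi(0))$ is small enough.
\end{proof}

In the rest of this section, $H$ is analytic, all $\mu_j$ vanish, and $0$ is not a strict local minimum of $U$. Then $n\ge1$, $\varphi=O(|q|^2)$ and $U=O(|q|^3)$. Replace $f^\sharp$ by $f^\sharp-\varphi(q)$ and $\pi_j$ by $\pi_j+\langle g^\sharp,\partial_j\varphi(q)\rangle$. This is a canonical point transformation: by the chain rule, (\ref{ham}) holds in the new variables with $\omega$ still given by (\ref{om}). Now
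\[
H=U(q)+Q(q,w),\qquad Q(q,0)=0,\qquad Q_w(q,0)=0,
\]
and $Q_{ww}(0,0)$ is the coercive form (\ref{hess}). The function $\hat Q(q,\hat w,\sigma)=\sigma^{-2}Q(q,\sigma\hat w)$ is analytic. Consequently, for small $\sigma>0$, $\|w\|\le C\sigma$ and $k\le3$,
\begin{equation}\label{Qb}
|d^kQ(\zeta_1,\dots,\zeta_k)|\le C\sigma^2\prod_{i=1}^k\big(|\delta q_i|+\sigma^{-1}\|\delta w_i\|\big),\qquad \zeta_i=(\delta q_i,\delta w_i).
\end{equation}

By \emph{definable} we mean definable in the o-minimal structure $\R_{\rm an}$, that is, globally subanalytic. We use cell decomposition, definable choice, and the fact that $\overline Y\setminus Y$ has lower dimension than $Y$ \cite{D}. The germ at $0^+$ of a definable function is a convergent Puiseux series. We call a tuple of such germs an \emph{arc}.

Let $\cR$ be the Levi-Civita field of formal series $\sum a_ks^k$ with real coefficients, rational exponents, and finitely many terms below each exponent. It is ordered so that $s$ is a positive infinitesimal, and it is complete. In $\cR$, the symbols $O(s^k)$ and $o(s^k)$ mean that all exponents are $\ge k$ and $>k$, respectively. The field $\cR$ is closed under restricted analytic functions and roots of positive elements. By the axiomatization and quantifier elimination in \cite[Section 2]{DMM}, it is an elementary extension of $\R_{\rm an}$ and of the field of convergent Puiseux series. Thus the facts above hold over $\cR$, and an arc satisfies a definable condition in $\cR$ if and only if it does so for all small real $s>0$.

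We distinguish two cases.

\smallskip
\noindent{\bf Case I:} $U$ takes negative values arbitrarily near $0$. We put $\mathcal U=U$.

\noindent{\bf Case II:} $U\ge0$, and $0$ is not an isolated zero. We put $\mathcal U=-\frac12$ where $U=0$, and $\mathcal U=+\infty$ elsewhere.

\smallskip
In both cases there are $\alpha>0$ and rational numbers $a$ and $\vartheta\in(0,1]$ such that
\begin{equation}\label{min}
\min_{|q|=\rho}\mathcal U=-\tfrac12\alpha^2\rho^a\big(1+O(\rho^\vartheta)\big).
\end{equation}
After a simultaneous rotation of $q$ and $\pi$, the minimum is attained on an arc $(\rho,0,\dots,0)+O(\rho^{1+\vartheta})$. We have $a\ge3$ in Case I, and $a=0$, $\alpha=1$ in Case II. Write $q=(s,y)$ and $\pi=(\pi_1,\pi^\perp)$ with $y,\pi^\perp\in\R^{n-1}$. Set
\[
\Phi_s(y)=\alpha^{-2}s^{2-a}\,\mathcal U(s,y),\qquad K(k)=k\big(k-1+\tfrac a2\big),\qquad \mathcal D=\tfrac a2+s\partial_s ,
\]
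and
\[
\ve=\alpha s^{a/2-1}\ \text{ in Case I},\qquad \ve=\ve_0/s\ \text{ in Case II},
\]
where $\ve_0>0$ is a small parameter. The function $K(k)$ is strictly increasing for $k\ge1$.

We look for a motion along a curve $\gamma(s)=(s,y(s))$, with speed $\dot s=\sigma=\ve s\nu(s)$ and with $w=\sigma\hat w(s)$. Primes denote derivatives in $s$. Testing (\ref{ham}) against $\delta w$, and prescribing the value of $Q$ through a function $\ell(s)$, we get
\begin{equation}\label{fast}
\hat Q_{\hat w}\,\delta w=\gamma'\cdot\delta\pi+\ve\,\omega^\sharp(\mathcal D(\nu\hat w),\delta w),\qquad \nu^2\hat Q=\tfrac12+\ell/s ,
\end{equation}
where $\hat Q$ is evaluated at $(\gamma,\hat w,\ve s\nu)$. Testing against $\delta y$ gives $\nabla_yU=\ve^2\cF$, where
\begin{equation}\label{force}
\cF[y,\ell]=-s\nu\,\mathcal D(\nu\hat\pi^\perp)-s^2\nu^2\hat Q_y .
\end{equation}
When (\ref{fast}) and (\ref{force}) are treated formally in Case II, we put $\ve=0$ in them. Let $\hat w_0$ be the vector with $\pi_1=1$ and all other components zero.

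\begin{lem}\label{L4}
For $(y,\ell)=o(s)$ in $\cR^n$, system (\ref{fast}) has a unique formal solution $\hat w=\hat w_0+o(1)$, $\nu=1+o(1)$, and $\cF[y,\ell]=o(s)$. If $a/2$ and the exponents of $y,\ell$ lie in $I^{-1}\mathbb Z$ for an integer $I$, so do those of $\cF[y,\ell]$. If $(\tilde y,\tilde\ell)-(y,\ell)=O(s^k)$ with $k>1$, then
\begin{equation}\label{lin}
\cF[\tilde y,\tilde\ell]-\cF[y,\ell]=-K(k)(\tilde y-y)+o(s^k).
\end{equation}
\end{lem}

\begin{proof}
At order zero, $(\hat w_0,1)$ solves (\ref{fast}). The linearization in $(\hat w,\nu)$ is triangular, with invertible diagonal entries $Q_{ww}(0,0)$ and $1$. The operator $\mathcal D$ preserves exponents and carries the factor $\ve=o(1)$. So the solution is obtained by a contraction, which produces only exponents in the group generated by those of the data and $a/2$, $1$. Since $\hat\pi^\perp=o(1)$, we get $\cF=o(s)$.

Subtract the systems for the two sets of data. The changes in $\hat w$ and $\nu$ are $O(s^{k-1})$. By (\ref{hess}), the change in $\hat\pi^\perp$, and hence in $\nu\hat\pi^\perp$, is $\tilde y'-y'+o(s^{k-1})$. Therefore $\cF$ changes by $-s\mathcal D(\tilde y'-y')+o(s^k)$, which is (\ref{lin}).
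\end{proof}

Fix a rational $k_1\in(1,1+\vartheta/2)$ with $\cF[0,0]=o(s^{k_1})$. Let $\Lambda_K=\Lambda_K(s)$ be the closed definable set of triples $c=(y,\ell,b)$, with $b$ of the same dimension as $y$, such that $|y|\le s^{k_1}$, $\Phi_s(y)=-\frac12s^2-s\ell$, and
\begin{equation}\label{sub}
\Phi_s(\tilde y)\ge\Phi_s(y)+b\cdot(\tilde y-y)-\tfrac K2|\tilde y-y|^2\qquad\text{whenever }|\tilde y|\le s^{k_1}.
\end{equation}
We write $\cF[c]=\cF[y,\ell]$. In Case I, (\ref{sub}) at an interior point implies $\nabla_yU=\ve^2b$. In Case II it says that $b$ is an outer normal to the slice of $\{U=0\}$. The first key lemma provides a formal motion.

\begin{lem}\label{L5}
There are a real $K>0$ and a triple $c_\infty\in\Lambda_K$ over $\cR$ with $c_\infty=o(s^{k_1})$ and $b_\infty=\cF[c_\infty]$.
\end{lem}

The second one approximates $c_\infty$ by arcs and supplies the vector field. It is essential that $C_0$ does not depend on the accuracy $M$.

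\begin{lem}\label{L6}
There is $C_0$ with the following property. For every integer $M\ge3$ there are $s_1>0$, an arc $c=(y,\ell,b)=o(s^{k_1})$, and a locally Lipschitz map $B(s,\eta)\in\R^{n-1}$, defined for $0<s\le s_1$ and $|\eta|\le s^2$, such that:
\begin{enumerate}
\item[(a)] $c(s)\in\Lambda_K(s)$ and $b-\cF[c]=O(s^{M+1})$.
\item[(b)] $B(s,0)=0$, and almost everywhere $|\nabla_\eta B|\le C_0$ and $|s\partial_sB|\le C_0M(|\eta|+s^M)$.
\item[(c)] Put $\fe=\ve s^M$ and
\[
\Psi(s,\eta)=U(s,y+\eta)-U(s,y)-\ve^2b\cdot\eta+K\ve^2|\eta|^2 .
\]
Let $0<s_0<s_1$, and in Case II let $\ve_0$ be small enough in terms of $s_0$ and $M$. Then, for $s_0\le s\le s_1$ and $|\eta|\le s^2$,
\[
\Psi\ge-\fe^2,\qquad |s\partial_s\Psi+B\cdot\nabla_\eta\Psi|\le C_0\big(|\Psi|+\ve^2|\eta|^2+\fe^2\big).
\]
\end{enumerate}
\end{lem}

\section{Proof of Theorem \ref{T1}}

Part (ii) follows from Lemmas~\ref{L2} and \ref{L3}, since the span of two eigenfunctions contains a nonzero vector orthogonal to $u$. For (i) it remains to prove instability in Cases I and II.

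We choose the parameters in this order: $M$ large, $s_1$ small, $s_0\in(0,s_1)$ arbitrary, and, in Case II, $\ve_0$ small. The constants $C$ and the symbols $O(\cdot)$ in the estimates along solutions do not depend on these choices.

\medskip\noindent{\bf The reference curve.}
Take $c$ and $B$ from Lemma~\ref{L6}. Let $(\hat w,\nu)$ be the formal solution of (\ref{fast}) for this $c$, truncated after order $M+2$. Put
\[
\sigma=\ve s\nu,\qquad \bar w=\sigma\hat w,\qquad \bar z=(\gamma,\bar w),\qquad T=\sigma\bar z' .
\]
On $[s_0,s_1]$ we have $\ve\le1$, $\frac12\le\nu\le2$, and
\begin{equation}\label{ref}
|s\sigma'|\le C\sigma,\qquad |\gamma'|+s|\gamma''|\le C,\qquad \|\bar w\|+s\|\bar w'\|+s^2\|\bar w''\|\le C\sigma .
\end{equation}
For $\zeta=((0,\delta y),\delta w)$ define
\begin{equation}\label{Rdef}
R(s)\zeta=\omega(T,\zeta)-dQ(\bar z)\zeta-\ve^2b\cdot\delta y .
\end{equation}
Its $\delta w$ part is $\sigma$ times the residual of the first equation in (\ref{fast}). Its $\delta y$ part is $\ve^2$ times the difference between the right side of (\ref{force}) and $b$. Also, $H(\bar z)$ equals a constant ($0$ in Case I, $\ve_0^2/2$ in Case II) plus $\ve^2s^2$ times the residual of the second equation in (\ref{fast}).

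These residuals are convergent Puiseux series of order at least $M+1$. In Case II, restoring $\ve=\ve_0/s$ adds terms which tend to $0$ in $C^1[s_0,s_1]$ as $\ve_0\to0$. Hence, with our order of choices,
\begin{equation}\label{res}
|R\zeta|+s|R'\zeta|\le\fe\big(\|\delta w\|+\ve|\delta y|\big),\qquad \Big|\frac{d}{ds}H(\bar z)\Big|\le\ve\fe .
\end{equation}

\medskip\noindent{\bf The modified energy.}
Let $z(t)=(q,w)$ be the solution with $z(0)=\bar z(s_0)$. Put $s=q_1(t)$ and
\[
\xi=z-\bar z(s)=((0,\eta),v),\qquad \cN=\|v\|+\ve|\eta| .
\]
We work on the maximal time interval on which $s\le s_1$ and $\cN\le\ve s^2$. There $|\eta|\le s^2$ and $\|w\|\le C\sigma$, so (\ref{Qb}) applies. Its factor corresponding to $\xi$ is $O(\cN/\sigma)$, and its factor corresponding to $\bar z'$ is $O(1/s)$.

By (\ref{ham}) and (\ref{res}), $\dot q-\sigma\gamma'=Q_\pi(z)-Q_\pi(\bar z)+O(\fe)$. Thus
\begin{equation}\label{vel}
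|\dot s-\sigma|+|\dot\eta|\le C(\cN+\fe),\qquad \tfrac14\ve s\le\dot s\le4\ve s .
\end{equation}
In particular $s$ increases. Define $\cE=\cE_0+\cE_1+M\ve^2|\eta|^2$, where
\[
\cE_0=H(z)-H(\bar z)-\omega(T,\xi),\qquad \cE_1=-\ve\nu\,(\pi-\bar\pi)^\perp\cdot B(s,\eta).
\]
By (\ref{Rdef}),
\[
\cE_0=\Psi-K\ve^2|\eta|^2+\big[Q(z)-Q(\bar z)-dQ(\bar z)\xi\big]-R\xi .
\]
By the coercivity of $Q_{ww}$ and (\ref{Qb}), the bracket is at least $C^{-1}\|v\|^2-C\sigma^2|\eta|^2$. Moreover $|\cE_1|\le C\ve|\eta|\|v\|$, $|R\xi|\le\fe\cN$ and $\Psi\ge|\Psi|-2\fe^2$. So for $M$ large,
\begin{equation}\label{low}
|\Psi|+\|v\|^2+M\ve^2|\eta|^2\le C(\cE+C\fe^2).
\end{equation}

\medskip\noindent{\bf The derivative of the modified energy.}
We use the conservation of $H(z)$, equation (\ref{ham}), and $\omega(T,\bar z')=0$. They give
\begin{align*}
\dot\cE_0&=-\dot s\,\frac{d}{ds}H(\bar z)+\sigma\,dH(z)\bar z'-\dot s\,\omega(T',\xi)\\
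&=\sigma\Big[\big(dH(z)-dH(\bar z)\big)\bar z'-\omega(T',\xi)\Big]-(\dot s-\sigma)\Big[\frac{d}{ds}H(\bar z)+\omega(T',\xi)\Big].
\end{align*}
By (\ref{ref}), the $q$ part of $T'$ is $O(\ve)$ and its $w$ part is $O(\ve^2)$. Hence $\omega(T',\xi)=O(\ve\cN)$, and the last term is $O(\ve(\cN+\fe)^2)$.

Differentiating (\ref{Rdef}) in $s$ gives $\omega(T',\xi)=d^2Q(\bar z)(\bar z',\xi)+(\ve^2b)'\cdot\eta+R'\xi$. So the first bracket equals
\[
\partial_s\big(\Psi-K\ve^2|\eta|^2\big)+\big[dQ(z)-dQ(\bar z)-d^2Q(\bar z)\xi\big]\bar z'-R'\xi .
\]
The middle term is $O(\cN^2/s)$ by (\ref{Qb}). Therefore
\begin{equation}\label{dE0}
\dot\cE_0=\ve\nu\,s\partial_s\Psi+O\big(\ve(\cN+\fe)^2\big).
\end{equation}

Next, $\dot\pi^\perp=-\nabla_yU(q)-Q_y(z)$, while (\ref{res}) gives $\sigma(\bar\pi^\perp)'=-\ve^2b-Q_y(\bar z)+O(\ve\fe)$. With (\ref{Qb}), (\ref{ref}) and (\ref{vel}), this yields
\[
\frac{d}{dt}(\pi-\bar\pi)^\perp=-\nabla_\eta\Psi+O\big(\ve(\cN+\fe)\big).
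\]
By Lemma~\ref{L6}(b), $|\frac{d}{dt}B(s,\eta)|\le C(\cN+\fe)+CM(\ve|\eta|+\fe)$ for almost every $t$. Also $\frac{d}{dt}(\ve\nu)=O(\ve^2)$. Hence
\begin{equation}\label{dE1}
\dot\cE_1=\ve\nu\,B\cdot\nabla_\eta\Psi+O\big(\ve(\cN+\fe)^2\big)+O\big(M\ve\|v\|(\ve|\eta|+\fe)\big).
\end{equation}
Finally, by (\ref{vel}), the derivative of $M\ve^2|\eta|^2$ is $O(M\ve^2|\eta|(\cN+\fe))$.

Add the three derivatives and apply Lemma~\ref{L6}(c) to the leading terms of (\ref{dE0}) and (\ref{dE1}). Since $M\ve|\eta|\|v\|\le\sqrt M(\|v\|^2+M\ve^2|\eta|^2)$, inequality (\ref{low}) gives
\[
\dot\cE\le C\ve\Big[\sqrt M\,(\cE+C\fe^2)+M^2\fe^2\Big].
\]
The right side is nonnegative. Using $s$ as the independent variable, we obtain from (\ref{vel})
\begin{equation}\label{gron}
s\frac{d\cE}{ds}\le C_1\sqrt M\,\cE+C_M\fe^2,\qquad \cE(s_0)=0,
\end{equation}
where $C_1$ is independent of $M$, and $C_M$ depends only on $M$.

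\medskip\noindent{\bf Conclusion.}
Fix $M$ so large that $2M-2>C_1\sqrt M$. Since $\fe^2$ is a constant multiple of $s^{2M+a-2}$, integration of (\ref{gron}) gives $\cE\le C_M\fe^2$, with a new $C_M$. By (\ref{low}),
\[
\cN\le C_M\,\ve s^M\le\tfrac12\ve s^2,
\]
provided $s_1$ was chosen small enough in terms of $M$ alone. So the bound $\cN\le\ve s^2$ persists, and by (\ref{vel}) the solution reaches $q_1=s_1$ in finite time. On the other hand, $\|z(0)\|\le Cs_0$, and $s_0$ is arbitrary. Hence $z=0$ is unstable, and Theorem~\ref{T1} is proved.\qed

\section{Proof of Theorems \ref{T2}--\ref{T3}}

\begin{proof}[Proof of Theorem \ref{T2}]
We use two results of \cite{LWY}, valid for small $h$. First, $L_+$ is invertible and has exactly one more negative eigenvalue than $\nabla^2G(x_0)$ (Theorems 2.7 and 4.1 there). Second, if $V\equiv0$, then $d''(\lambda)=c_*h^{N+4}(\Theta(x_0)+o(1))$ with $c_*>0$ (Section 3 there). The first fact and Theorem~\ref{T1}(ii) give (a). Part (c) follows from (a), (b) and the second fact.

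For (b), $L_+$ has a single negative eigenvalue $-\mu_0$, with eigenfunction $\chi>0$ of unit $L^2$ norm, and $L_+$ is coercive on $\chi^\perp$. The branch $u_\mu$ is $C^1$, and it is analytic if $N\le2$. We have $d'(\mu)=\frac12\|u_\mu\|_2^2$. The derivative $u'=\partial_\mu u_\mu|_{\mu=\lambda}$ satisfies $L_+u'=-u$, so $\langle u',\chi\rangle=\langle u,\chi\rangle/\mu_0>0$. Put $S_\mu=E+\frac\mu2\|\cdot\|_2^2$. If $\|\phi\|_2=\|u\|_2$, then
\begin{equation}\label{leg}
E(\phi)-E(u)=\big[d(\mu)-d(\lambda)-(\mu-\lambda)d'(\lambda)\big]+\big[S_\mu(\phi)-S_\mu(u_\mu)\big].
\end{equation}

Suppose that $d$ is strictly convex near $\lambda$. For real $\phi$ near $u$, choose $\mu$ with $\langle\phi-u_\mu,\chi\rangle=0$. The second bracket is then at least $C^{-1}\|\phi-u_\mu\|_{H^1}^2$, so $E(\phi)>E(u)$ unless $\phi=u$. Since $H(f,g)\ge H(f,0)+C^{-1}\|g\|^2$ near $0$, $u$ is a strict local minimizer, and $\psi_h$ is stable.

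If $d''(\lambda)<0$, then $f=\chi-\langle u,\chi\rangle u'/d''(\lambda)$ is orthogonal to $u$ and
\[
\langle L_+f,f\rangle=-\mu_0+\langle u,\chi\rangle^2/d''(\lambda)<0 .
\]
So $\psi_h$ is unstable.

Finally, suppose that $N\le2$, that $d''(\lambda)=0$, and that $d$ is not strictly convex near $\lambda$. Take $\phi=\|u\|_2u_\mu/\|u_\mu\|_2$, which is off the orbit for $\mu\ne\lambda$ near $\lambda$. The second bracket in (\ref{leg}) is $O(|d'(\mu)-d'(\lambda)|^2)$. If $d$ is affine, then $E(\phi)=E(u)$. Otherwise, by analyticity, there is $k\ge3$ such that on one side of $\lambda$ the first bracket is at most $-C^{-1}|\mu-\lambda|^k$, while the second is $O(|\mu-\lambda|^{2k-2})$. In either case $u$ is not a strict local minimizer, and Theorem~\ref{T1}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
In local coordinates, take $X=\R^k$ with the Euclidean product, let $f$ be the position and $g$ the momentum, and normalize the Hamiltonian to vanish at the equilibrium. It has all the properties listed in Lemma~\ref{L1}. It has a strict local minimum exactly when the potential has one. The result follows from Lemmas~\ref{L2} and \ref{L3} and Section 3.
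\end{proof}

\section{Appendix A}

Here we prove Lemma~\ref{L5}. We work over $\cR$, where minimizers of the definable problems below exist because they exist over $\R$. For real $k\ge k_1$, an \emph{approximate solution of order $k$} is a triple
\[
c\in\Lambda_{K(k)}\quad\text{with}\quad c=o(s^{k_1}),\qquad b-\cF[c]=o(s^k).
\]
If $c\in\Lambda_K$ and $\tilde c\in\Lambda_{\tilde K}$ with $K,\tilde K$ real, then (\ref{sub}), used in both directions, gives
\begin{gather}
(\tilde b-b)\cdot(\tilde y-y)\ge-\tfrac12(K+\tilde K)|\tilde y-y|^2,\label{mono}\\
s|\tilde\ell-\ell|\le C\big(|b|+|\tilde b|+|\tilde y-y|\big)|\tilde y-y| .\label{lip}
\end{gather}

\medskip\noindent{\bf Step 1: a first approximation.}
By (\ref{min}), for $|y|\le s^{k_1}$,
\[
\Phi_s(y)\ge-\tfrac12s^2-\tfrac12\big(K(1)+o(1)\big)|y|^2-Cs^{2+\vartheta}.
\]
On the minimizing arc, $y=O(s^{1+\vartheta})$ and $\Phi_s(y)=-\frac12s^2+O(s^{2+\vartheta})$. Since $K(k_1)>K(1)$, a minimizer $y$ of $\Phi_s+\frac12K(k_1)|y|^2$ on $|y|\le s^{k_1}$ is $O(s^{1+\vartheta/2})$. The corresponding $\ell$ is $O(s^{1+\vartheta})$. With $b=-K(k_1)y$, the triple lies in $\Lambda_{K(k_1)}$. By (\ref{lin}) and the choice of $k_1$, it is an approximate solution $c_1$ of order $k_1$.

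\medskip\noindent{\bf Step 2: improving the order.}
Let $\kappa>k_1$, $(y^0,\ell^0)=o(s^{k_1})$ and $c^0=(y^0,\ell^0,\cF[y^0,\ell^0])$. Assume that for every $k<\kappa$ there is an approximate solution $c$, of some order $k'<\kappa$, with $c-c^0=o(s^k)$. We claim that there is an approximate solution $c^*$ of order $\kappa$ with $c^*-c^0=O(s^\kappa)$.

Let $y^*$ minimize
\[
\Phi_s(y)-b^0\cdot y+\tfrac12K(\kappa)|y-y^0|^2\qquad\text{on }|y|\le s^{k_1}.
\]
Let $\ell^*$ correspond to $y^*$, and put $b^*=b^0-K(\kappa)(y^*-y^0)$. Minimality means that $c^*\in\Lambda_{K(\kappa)}$. For $c$ as in the assumption, $b^*-b=-K(\kappa)(y^*-y)+o(s^k)$. So (\ref{mono}) gives
\[
\tfrac12\big(K(\kappa)-K(k')\big)|y^*-y|\le o(s^k).
\]
With (\ref{lip}), $c^*-c^0=o(s^k)$ for all $k<\kappa$, that is, $c^*-c^0=O(s^\kappa)$. By (\ref{lin}), $\cF[c^*]=b^*+o(s^\kappa)$. This proves the claim.

In particular, let $c$ have order $k$. Choose $\kappa>k$ with $b-\cF[c]=O(s^\kappa)$, and take $(y^0,\ell^0)=(y,\ell)$. We see that the ball $c+o(s^k)$ contains an approximate solution of order greater than $k$.

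\medskip\noindent{\bf Step 3: accumulating orders.}
Let $c_j$ be approximate solutions of strictly increasing orders $k_j\to\kappa<\infty$, such that the balls $\mathbb B_j=c_j+o(s^{k_j})$ are nested. We claim that the balls have a common point.

The set $\Lambda=\Lambda_{K(\kappa)}$ contains all $c_j$. Choose a definable $Y\subset\Lambda$ of least dimension $r$ that meets every ball. In any finite definable partition of $Y$, some piece meets every ball. Partition $Y$ according to the coordinate $r$-plane on which its tangent space has the largest projection, and use cell decomposition. We may thus assume that, after a permutation of coordinates, $Y$ is the graph of a $C^3$ map $\cG$ on an open set, that $|D\cG|\le C$ with $C$ real, and that each third-order partial derivative of each component has constant sign.

The set $\overline Y\setminus Y\subset\Lambda$ has lower dimension, so it misses some ball $\mathbb B_{j_1}$. Let $j\ge j_1$, and let $\mathbb B_j'$ be the projection of $\mathbb B_j$ to the $r$-plane. Follow segments in $\mathbb B'_j$ starting below a point of $Y\cap\mathbb B_j$. Since $|D\cG|\le C$, the graph stays in $\mathbb B_j$ and cannot reach $\overline Y\setminus Y$. So $Y\cap\mathbb B_j$ is the graph of $\cG$ over all of $\mathbb B_j'$.

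Fix a rational $k_*\in(k_{j_1},\kappa)$. The ball $\mathbb B'_{j_1}$ is invariant under translations of length $s^{k_*}$. Each first derivative of $\cG$ is bounded, and is convex or concave along coordinate lines. Hence, as in Gromov's lemma \cite{Gro},
\[
|D^2\cG|\le Cs^{-k_*}\qquad\text{on }\mathbb B'_{j_1}.
\]
So for large $j$ we have $D\cG=\cG_0+o(1)$ on $\mathbb B_j'$, for a fixed real matrix $\cG_0$. Moreover, $\cG$ differs on $\mathbb B_j'$ from an affine map, with linear part $\cG_0+o(1)$, by $o(s^{2k_j-k_*})$.

Let $\mathcal V\subset\R^{2n-1}$ be the graph of $\cG_0$. Each $(y^\circ,\ell^\circ,b^\circ)\in\mathcal V$ is the leading coefficient of the difference of two points of $Y\cap\mathbb B_j$, unless it is zero. By (\ref{mono}) and (\ref{lip}), $\ell^\circ=0$ and $b^\circ\cdot y^\circ\ge-K(\kappa)|y^\circ|^2$. So the linear map $b^\circ+\mu y^\circ$ is injective on $\mathcal V$ for $\mu>K(\kappa)$. Its minors are polynomials in $\mu$, so it is injective for all but finitely many real $\mu$.

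Fix $j_0$ so large that $2k_{j_0}-k_*>\kappa$ and that $b^\circ+K(k)y^\circ$ is injective on $\mathcal V$ for all $k\in(k_{j_0},\kappa)$. Choose an integer $I$ such that $I^{-1}\mathbb Z$ contains $a/2$ and all exponents $\le\kappa$ occurring in $c_{j_0}$ and in the coefficients of the affine map for $\mathbb B'_{j_0}$.

Suppose that for some $j>j_0$ the series $c_j$ has an exponent $k\le k_j$ outside $I^{-1}\mathbb Z$. Take the least such $k$, and let $(y^\circ,\ell^\circ,b^\circ)\ne0$ be its coefficient. Then $k>k_{j_0}$. Since $Y$ meets $\mathbb B_j$, the point $c_j$ lies on the graph of the affine map up to $o(s^{k_j})$. Comparing coefficients of $s^k$ gives $(y^\circ,\ell^\circ,b^\circ)\in\mathcal V$. Now let $\tilde c$ be the sum of the terms of $c_j$ of order less than $k$. By Lemma~\ref{L4}, $\cF[\tilde c]$ has no term $s^k$, and
\[
\cF[c_j]=\cF[\tilde c]-K(k)y^\circ s^k+o(s^k).
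\]
As $b_j-\cF[c_j]=o(s^{k_j})$, we get $b^\circ+K(k)y^\circ=0$. This contradicts injectivity.

Thus the terms of $c_j$ of order $\le k_j$, which are shared by all later $c_i$, have exponents in the finite set $I^{-1}\mathbb Z\cap(0,\kappa)$. Their sum is eventually independent of $j$, and it lies in every ball.

\medskip\noindent{\bf Step 4: passage to the limit.}
Start from $c_1$. Given $c_j$ of order $k_j$, let $\kappa_j$ be the supremum of the orders of the approximate solutions in $\mathbb B_j$. By Step 2, $\kappa_j>k_j$. Choose $c_{j+1}\in\mathbb B_j$ of order $k_{j+1}>k_j$ with $k_{j+1}\ge\min(j,\kappa_j-1/j)$.

Suppose that $k_j\to\kappa<\infty$. Then $\kappa_j\to\kappa$. By Step 3 the balls have a common point $(y^0,\ell^0,\cdot)$. By (\ref{lin}), $c^0=(y^0,\ell^0,\cF[y^0,\ell^0])$ is also a common point. Two applications of Step 2 give an approximate solution of order greater than $\kappa$ which lies in every ball. This is a contradiction.

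So $k_j\to\infty$, and $c_j$ converges in $\cR$ to some $c_\infty=o(s^{k_1})$. We have $b_\infty=\cF[c_\infty]$ by (\ref{lin}), and $\Phi_s(y_\infty)=-\frac12s^2-s\ell_\infty$ because the graph of $\Phi_s$ is closed.

Let $|\tilde y|\le s^{k_1}$ and $\tilde y\ne y_\infty$. For large $j$, $|c_j-c_\infty|/|\tilde y-y_\infty|^2$ is infinitesimal. Then (\ref{sub}) for $c_j$ implies (\ref{sub}) for $c_\infty$ at this $\tilde y$, with the real constant $K(k_j)+1$. Hence $c_\infty\in\Lambda_K$ for every infinitely large $K\in\cR$. The set of admissible $K$ is definable, so it is an interval with an infimum in $\cR\cup\{-\infty\}$. This infimum cannot be infinitely large, since half of it would then be admissible. So the set contains a positive real number.\qed

\section{Appendix B}

Here we prove Lemma~\ref{L6}. We use the existence of Lipschitz stratifications \cite{P2,NV}, together with their characterization in \cite[Proposition 1.5]{P1}:

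\begin{quote}
Let $\Omega$ be a compact subanalytic set, with finitely many given subanalytic subsets, one of them a point. Then $\Omega$ has a finite subanalytic stratification compatible with these subsets, and there is a constant $C$, with the following property. Let $\Omega^j$ be the union of the strata of dimension $\le j$. If $j\ge1$ and $\Omega^{j-1}\subset A\subset\Omega^j$, then every $L$-Lipschitz vector field on $A$ that is tangent to the strata extends to a $CL$-Lipschitz tangent field on $\Omega^j$.
\end{quote}

By iteration the field extends to $\Omega$. If the given field is definable, the extension can be taken definable, as follows. Let $W^\flat$ be the coordinatewise McShane extension, which is definable. Let $W^\natural$ be the extension above, and $\Pi_x$ the orthogonal projection on the tangent space of the stratum of $x$. Applying the statement to $A=\Omega^{j-1}\cup\{x\}$ gives
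\[
\|\Pi_x-\Pi_{x'}\|\le C|x-x'|/\dist(x,\Omega^{j-1})\qquad\text{for }x,x'\in\Omega^j\setminus\Omega^{j-1}.
\]
Since $W^\flat-W^\natural$ is Lipschitz and vanishes on $\Omega^{j-1}$, the definable field $\Pi W^\flat=W^\natural+\Pi(W^\flat-W^\natural)$ is a $CL$-Lipschitz tangent extension, with a larger $C$.

\medskip\noindent{\bf Step 1: the stratification.}
Decompose the real definable set $\{(s,c):s>0,\ c\in\Lambda_K(s)\}$ into $C^1$ cells. Let $Y$ be the cell whose extension to $\cR$ contains $(s,c_\infty)$. Define functions of $(s,c,\eta)$ by
\begin{align*}
\text{Case I:}\quad&P_1=U(s,y+\eta)-U(s,y)-\ve^2b\cdot\eta+K\ve^2|\eta|^2,&&P_2=0;\\
\text{Case II:}\quad&P_1=U(s,y+\eta),&&P_2=-b\cdot\eta+K|\eta|^2 .
\end{align*}
The map $P=(P_1,P_2)$ does not involve $\ve_0$. It is Lipschitz near $0$ for $s\ge0$ (recall that $a\ge3$ in Case I), it is $C^1$ for $s>0$, and it vanishes on $Y\times\{0\}$. Over $Y$ we have $\Psi=P_1+\ve^2P_2$.

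For small fixed $s_*$ let
\[
\Omega=\{(s,c,\eta,\tau):\ \tau\in\R^2,\ |(c,\eta,\tau)|\le s\le s_*\}.
\]
Take a Lipschitz stratification of $\Omega$ compatible with the origin, the graph $\{\tau=P\}$, the sets $\{\eta=0\}$, $\{\tau_1=0\}$, $\{\tau_2=0\}$, and $Y\times\R^{n-1}\times\R^2$.

Over $\cR$, the point $(s,c_\infty,0,0)$ lies in a stratum $S\subset Y\times\{0\}\times\{0\}$, of dimension $r\ge1$. Its distance to the closed set $\Omega^{r-1}$ is at least $2s^D$ for some integer $D\ge2$. For any integer $M'$, a truncation of $c_\infty$ is within $O(s^{M'})$ of the slice of $S$. Since the convergent series form an elementary substructure, there is an arc $c$ with
\[
\mathbf c(s):=(s,c(s),0,0)\in S,\qquad c-c_\infty=O(s^{M'}).
\]
Let $c_*$ be such an arc for $M'=D+2$, fixed once and for all. Given $M$, let $c$ be such an arc for $M'=\max(D+2,M+1)$. By (\ref{lin}), $c$ satisfies (a).

\medskip\noindent{\bf Step 2: a tangent field with a uniform Lipschitz constant.}
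Take a second Lipschitz stratification, which refines the first and is compatible with the arc $\mathbf c_*$. Near $0$, its one-dimensional strata are finitely many arcs $(s,\alpha_i(s))$ with $|\alpha_i|\le s$. Their Puiseux expansions show that $(s\alpha_i')'$ is bounded and that $|s\alpha_i'-s\alpha_j'|\le C|\alpha_i-\alpha_j|$. So the field $s(1,\alpha_i')$ is Lipschitz on their union near $0$. Cut it off in $s$ and extend it. We get a definable Lipschitz field $W_*$ on $\Omega$, independent of $M$, which is tangent to the strata of the first stratification and satisfies $W_*(\mathbf c_*)=s\mathbf c_*'$ for small $s$.

We now return to the first stratification. The arc $s\mathbf c'-W_*(\mathbf c)$ is tangent to $S$ along $\mathbf c$ and is $O(s^{D+2})$, while $\dist(\mathbf c,\Omega^{r-1})\ge s^D$. Cut it off for $s_1\le s\le2s_1$, and extend it by zero to $\Omega^{r-1}$. If $s_1$ is small, the resulting field is $1$-Lipschitz. Extend it to $\Omega$ and add it to $W_*$. We obtain a definable tangent field $W$ such that
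\[
W(\mathbf c(s))=s\mathbf c'(s)\qquad(0<s\le s_1),
\]
and whose Lipschitz constant does not depend on $M$. From now on the constants are independent of $M$, and we decrease $s_1$ when necessary.

\medskip\noindent{\bf Step 3: definition of $B$ and proof of (b).}
For $|\eta|\le s^2$, evaluate $W$ at the point $(s,c(s),\eta,P(s,c(s),\eta))\in\Omega$. The resulting vector is $O(s)$, is $C$-Lipschitz in $\eta$, and has first component $s+O(|\eta|)$. Multiply it by a scalar to make this component equal to $s$, and write the result as
\[
\big(s,\ sc'+\delta c,\ W_\eta,\ W_\tau\big),\qquad \delta c=(\delta y,\delta\ell,\delta b).
\]
The maps $\delta c$ and $W_\eta$ are definable and locally Lipschitz. They are $C$-Lipschitz in $\eta$ and vanish at $\eta=0$. Put
\[
B=W_\eta+\delta y .
\]

Only the bound on $\partial_sB$ remains to be proved in (b). A bounded Puiseux series $\beta$ satisfies $|s\beta'|\le2M|\beta|+s^M$ for small $s$, as one sees by comparing its order with $M$. Let $\eta(s)$ be any arc in the open dense set where $B$ is $C^1$. Applying this to $\eta(s)$ and to $B(s,\eta(s))=O(|\eta(s)|)$, we get, for small $s$,
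\[
|s\partial_sB|\le\Big|s\frac{d}{ds}B(s,\eta(s))\Big|+C|s\eta'|\le CM(|\eta|+s^M).
\]
The $C^1$ points violating this bound form a definable set. By definable choice, it would contain an arc if it accumulated at $s=0$. So (b) holds for small $s_1$.

\medskip\noindent{\bf Step 4: proof of (c).}
The $\tau_i$ component of $W$ is Lipschitz and vanishes on $\{\tau_i=0\}$. Hence $|W_{\tau_i}|\le C|P_i|$. Let $\mathcal L=s\partial_s+B\cdot\nabla_\eta$ act on $P_i(s,c(s),\eta)$. Tangency to the graph of $P$ gives
\[
\mathcal LP_i=W_{\tau_i}+\nabla_\eta P_i\cdot\delta y-\partial_cP_i\,\delta c .
\]

In Case I, $\nabla_yU(s,y)=\ve^2b$, so the last two terms for $i=1$ add up to $\ve^2\eta\cdot(2K\delta y+\delta b)$. This is $O(\ve^2|\eta|^2)$. Moreover $\Psi=P_1\ge0$ by (\ref{sub}), since $|y+\eta|\le s^{k_1}$. This proves (c) in Case I.

In Case II, the last two terms cancel for $i=1$. For $i=2$ they equal $-b\cdot\delta y+O(|\eta|^2)$. Both $(s,sc'+\delta c)$ and $(s,sc')$ are tangent to $Y$. So $\delta c$ is the velocity of a two-sided $C^1$ curve through $c(s)$ in the slice of $Y$, and hence in $\Lambda_K(s)$. Along this curve $\Phi_s$ is constant, and (\ref{sub}) forces $b\cdot\delta y=0$. Therefore
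\begin{equation}\label{LP}
|\mathcal L\Psi|\le C\big(P_1+\ve^2|P_2|+\ve^2|\eta|^2\big).
\end{equation}

By (\ref{sub}), $P_2\ge0$ wherever $P_1=0$. On the compact set $\{s_0\le s\le s_1,\ |\eta|\le s^2\}$, the negative part of $P_2$ is therefore at most $\frac14s^{2M}+C_*P_1$, with $C_*$ depending on $s_0$ and $M$. If $\ve_0$ is so small that $C_*\ve^2\le\frac14$ there, then
\[
\Psi\ge\tfrac12P_1+\ve^2|P_2|-\tfrac12\fe^2 .
\]
Together with (\ref{LP}), this proves (c) in Case II.\qed

\end{document}
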